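# Sparse Cuts in Directed Graphs via Gaussian Rounding

Claude

*Autonomous unpublished manuscript*

**Abstract**

Cheeger's inequality bounds the conductance of an undirected graph by the square root of an eigenvalue. For a directed graph $G$, Lau, Tung and Wang proved the bound $\phi(G)=\mathcal O\big(\sqrt{\lambda_2^*\log(1/\lambda_2^*)}\big)$, where $\lambda_k^*$ is the largest $k^{th}$ Laplacian eigenvalue of an Eulerian reweighting of $G$. They left open whether the logarithm is needed. We show that it is not:
$$\lambda_2^*/2\;\leqslant\;\phi(G)\;\leqslant\;7\sqrt{\lambda_2^*}.$$
This is tight up to constants, and it gives a polynomial-time algorithm that finds a directed cut of conductance $\mathcal O(\sqrt{\mathsf{OPT}})$. We remove the corresponding loss for directed vertex expansion as well.

We also prove higher-order and bipartite Cheeger inequalities for directed graphs. They show that $\lambda_k^*$ measures how close $G$ is to having $k$ strong components, and that a signless variant measures how close $G$ is to having a bipartite one. The proofs adapt the method of Louis, Raghavendra, Tetali and Vempala: round an embedding with Gaussians, and analyze the resulting cuts without passing through the Rayleigh quotients of the rounded vectors.

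# 1 Introduction

Let $G=(V,E,w)$ be a directed graph with positive arc weights. Let $d_i$ be the total weight of the arcs entering or leaving $i$, let $\mathrm{vol}(S)=\sum_{i\in S}d_i$, and let $\delta^+(S)$ be the set of arcs leaving $S$. The directed conductance is
$$\phi(S)\stackrel{\text{def}}{=}\frac{w(\delta^+(S))}{\min\{\mathrm{vol}(S),\mathrm{vol}(\bar S)\}},\qquad \phi(G)\stackrel{\text{def}}{=}\min_{\emptyset\ne S\subsetneq V}\phi(S).$$
For undirected graphs, Cheeger's inequality [Alo86, AM85] places the conductance between an eigenvalue and its square root. It thus provides both a certificate of expansion and a partitioning algorithm.

Lau, Tung and Wang [LTW23] found an efficiently computable quantity that plays this role in directed graphs. A *circulation* is a function $A:E\to\mathbb R_{\geqslant0}$ whose inflow equals its outflow at every vertex. Let $\mathcal A$ be the set of circulations with $A\leqslant w$. Let $\lambda_k(A)$ be the $k^{th}$ smallest eigenvalue of the quadratic form $\frac12\sum_{ij\in E}A_{ij}(f_i-f_j)^2$ relative to $\sum_id_if_i^2$, and put
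$$\lambda_k^*\stackrel{\text{def}}{=}\max_{A\in\mathcal A}\lambda_k(A).$$

**Theorem 1.1** ([LTW23])**.** *For every directed graph,* $\ \Omega(\lambda_2^*)\leqslant\phi(G)\leqslant\mathcal O\big(\sqrt{\lambda_2^*\log(1/\lambda_2^*)}\big)$.

Their paper leaves open whether this logarithm, and a similar one for vertex expansion, can be removed. It also leaves open whether the higher-order and bipartite Cheeger inequalities have directed versions. We answer these questions. Our main result is the following.

**Theorem 1.2.** *For every directed graph,*
$$\frac{\lambda_2^*}{2}\leqslant\phi(G)\leqslant7\sqrt{\lambda_2^*}.$$
*A set meeting the upper bound can be found in randomized polynomial time.*

In particular, the set found has conductance at most $10\sqrt{\phi(G)}$. The bidirected cycle shows that the upper bound is tight up to its constant. Under the Small-Set Expansion Hypothesis, no polynomial-time algorithm improves on the order $\sqrt{\phi(G)}$, even for undirected graphs [RST12].

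For vertex expansion, fix positive vertex weights $\pi$. Let $\partial^+S$ be the set of out-neighbors of $S$ outside $S$, and let
$$\psi(G)\stackrel{\text{def}}{=}\min_{\emptyset\neq S\subsetneq V}\frac{\pi(\partial^+S)}{\min\{\pi(S),\pi(\bar S)\}}.$$
Define $\lambda_2^{v}$ like $\lambda_2^*$, but with $\pi$ in place of $d$, and with the constraint $A\leqslant w$ replaced by the constraint that the inflow at each $i$ is at most $\pi_i$. Let $\Delta$ be the largest number of arcs at a vertex. The bound of [LTW23] is $\psi(G)=\mathcal O\big(\sqrt{\lambda_2^v\log(\Delta/\lambda_2^v)}\big)$.

**Theorem 1.3.** *For every directed graph and every $\pi$,* $\ \lambda_2^v/2\leqslant\psi(G)\leqslant\mathcal O\big(\sqrt{\lambda_2^v\log(2\Delta)}\big)$.

This matches the bound for undirected graphs [KLT22], where the dependence on $\Delta$ is optimal under the same hypothesis [LRV13].

Next we turn to many cuts. A small value of $\lambda_k^*$ does not give $k$ disjoint sets that each have few outgoing or few incoming arcs. For example, the path $1\to2\to3$ has $\lambda_3^*=0$. We therefore allow a set to sit in the middle of the graph. Given an ordered partition $(L,S,R)$ of $V$, in which $L$ and $R$ may be empty, call an arc *backward* if it goes from a later part to an earlier one. Define
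$$\theta(S)\stackrel{\text{def}}{=}\min_{L,R}\frac{w(\text{backward arcs})}{\mathrm{vol}(S)},\qquad\theta_k(G)\stackrel{\text{def}}{=}\min_{S_1,\dots,S_k}\max_a\theta(S_a),$$
where $S_1,\dots,S_k$ are disjoint and nonempty. Then $\theta_k(G)=0$ exactly when $G$ has at least $k$ strong components. If $G$ is Eulerian, Lemma 4.1 gives $\theta(S)=w(\delta^+(S))/\mathrm{vol}(S)$, so $\theta_k$ extends the usual $k$-way expansion.

**Theorem 1.4.** *For every directed graph and all $1\leqslant p\leqslant k\leqslant|V|$,*
$$\theta_k(G)\geqslant\frac{\lambda_k^*}{2}\qquad\text{and}\qquad\theta_p(G)\leqslant C\,\frac{k}{k-p+1}\sqrt{k\,\lambda_k^*\log(2k)},$$
*where $C$ is an absolute constant. The $p$ sets can be found in randomized polynomial time.*

Unlike in undirected graphs, a polynomial factor in $k$ cannot be avoided.

**Proposition 1.5.** *For every $k\geqslant8$ there is a directed graph with $\lambda_k^*\leqslant1/(2k)$ and $\theta_p(G)\geqslant1/16$ for all $k/2\leqslant p\leqslant k$.*

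So for $p=\lceil0.9k\rceil$, say, Theorem 1.4 is tight up to $\mathcal O(\sqrt{\log k})$. For $p=k$ it gives the factor $k^{3/2}\sqrt{\log k}$, and we do not know the best exponent between $1/2$ and $3/2$.

The factor $\sqrt k$ arises because many sets may each be charged for the same arcs. If each arc is charged only once, it disappears.

**Theorem 1.6.** *For every directed graph and $1\leqslant k\leqslant|V|$, there are a nonempty $U\subseteq V$ and a set of arcs $F$ with*
$$w(F)\leqslant C\sqrt{\lambda_k^*\log(2k)}\;\mathrm{vol}(U),$$
*such that $U$ is a union of strong components of $G-F$, each of volume at most $4\,\mathrm{vol}(V)/k$.*

In a bidirected graph, $F$ must contain an arc from every antiparallel pair that joins two such components. Theorem 1.6 therefore contains the small-set expansion bound of [LRTV12], which is optimal up to constants.

Finally, let $\zeta^*$ be the maximum over $A\in\mathcal A$ of the least eigenvalue of $\frac12\sum_{ij\in E}A_{ij}(f_i+f_j)^2$ relative to $\sum_id_if_i^2$. Consider an ordered partition $(L,S,R)$ with $S\neq\emptyset$, and a splitting $S=S^+\sqcup S^-$. Call an arc *bad* if it is backward, or lies inside $S^+$, or lies inside $S^-$. Let $\beta(G)$ be the least value of $w(\text{bad arcs})/\mathrm{vol}(S)$. It vanishes exactly when some strong component is bipartite.

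**Theorem 1.7.** *For every directed graph,* $\ \zeta^*/2\leqslant\beta(G)\leqslant4\sqrt{\zeta^*}$.

## 1.1 Related work

The spectral bounds of Fill [Fil91] and Chung [Chu05] for directed graphs measure cuts by the stationary flow of a random walk, which can be very different from $w$. Yoshida [Yos16] proved a Cheeger inequality for $\phi(G)$ using a nonlinear Laplacian, whose eigenvalue is not known to be efficiently computable. Semidefinite programming gives an $\mathcal O(\sqrt{\log n})$ approximation for directed sparsest cut [ACMM05].

Reweighted eigenvalues originate in the fastest mixing Markov chain problem [BDX04]. They were related to undirected vertex expansion in [OZ22, KLT22] and to directed graphs in [LTW23], with fast algorithms in [LTW24]. To our knowledge, the bounds of [LTW23] quoted above were the best known. Our embeddings come from [KLT22, LTW23], and Lemma 3.2 is in essence the threshold rounding of [LTW23].

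For undirected graphs, higher-order Cheeger inequalities are due to Louis, Raghavendra, Tetali and Vempala [LRTV12] and to Lee, Oveis Gharan and Trevisan [LOT14]. Li [Li26] recently obtained the optimal bound with exactly $k$ sets. The bipartite inequality is due to Trevisan [Tre09].

We take two ideas from [LRTV12]. The first is to bound the $\ell_1$ quotient that governs the final cut directly, when Gaussian rounding spoils the Rayleigh quotient. The second is to send each vertex to the Gaussian on which it scores highest, a step related to [CMM06], and to control the resulting masses by isotropy and a Hermite expansion. Smoothing the cells and merging the light ones follows [LOT14]. Lemma 3.10 uses the Maurey–Pisier rotation argument [Pis86].

## 1.2 Notation

Graphs have $n\geqslant2$ vertices, no loops and no isolated vertices. Let $D=\mathrm{diag}(d_i)$. Let $L_A$ be the matrix of the form $\frac12\sum_{ij\in E}A_{ij}(f_i-f_j)^2$, and let $\mathcal L_A=D^{-1/2}L_AD^{-1/2}$.

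For $x\in\mathbb R^V$ we write $\|x\|_1=\sum_id_i|x_i|$ and $\mathrm{dev}(x)=\min_{\nu\in\mathbb R}\|x-\nu\|_1$. The function $\mathrm{dev}$ is a seminorm, and the minimum is attained at any $d$-weighted median of $x$. For an arc $e=ij$ we put $(\nabla x)_e=|x_i-x_j|$. For $c:E\to\mathbb R_{\geqslant0}$ we put
$$N(c)\stackrel{\text{def}}{=}\max_{A\in\mathcal A}\sum_eA_ec_e.$$
Given vectors $u_i$, we write $\tilde u_i=u_i/\|u_i\|$ when $u_i\ne0$. In algorithmic statements we treat semidefinite programs as solved exactly.

## 1.3 Organization

Section 2 gives the algorithms. Section 3 proves the upper bounds in Theorems 1.2, 1.3 and 1.4, and Theorem 1.6. The lower bounds are in Section 4. Theorem 1.7 is proved in Section 5, and Proposition 1.5 in Section 6.

# 2 Algorithms

The algorithm for one cut appears in Figure 1.

> Input: a directed graph $G$.
>
> 1. **Embedding.** Compute the centered embedding $(u_i)$ of Lemma 3.7(b).
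> 2. **Gaussian rounding.** Draw a standard Gaussian vector $g$ and set $f_i=\langle g,u_i\rangle$. Let $\nu$ be a $d$-weighted median of $f$, and set $x_i=(f_i-\nu)|f_i-\nu|$.
> 3. **Sweep.** Compute the potential $r$ of Fact 3.8 for $c=\nabla x$. Output the best set of the form $\{r+x>t\}$ or $\{r-x>t\}$.

Figure 1: Finding one directed cut

The algorithm for many cuts appears in Figure 2. Its parameters are
$$s=k-p+1,\qquad m=8k^2,\qquad B=2+\sqrt{2\ln(2m)},\qquad\eta=\frac{s}{8kB}.$$

> Input: a directed graph $G$ and integers $p\leqslant k$.
>
> 1. **Embedding.** Compute the embedding $(u_i)$ of Lemma 3.7(a).
> 2. **Gaussian rounding.** Draw independent standard Gaussian vectors $g_1,\dots,g_m$. For a unit vector $y$ let
> $$h_a(y)=\min\Big\{1,\ \frac1\eta\Big(|\langle g_a,y\rangle|-\max_{b\ne a}|\langle g_b,y\rangle|\Big)_+\Big\}.$$
> Set $x_a(i)=\|u_i\|^2h_a(\tilde u_i)$, or $0$ if $u_i=0$. Set $M_a=\|x_a\|_1$.
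> 3. **Merging.** Each index with $M_a\geqslant1/16$ forms its own group. Pack the other indices greedily into groups of total mass in $[1/16,1/8)$, and discard a remainder of mass less than $1/16$. For a group $\Gamma$ let $x_\Gamma=\sum_{a\in\Gamma}x_a$.
> 4. **Sweep.** Apply Lemma 3.4 to each $x_\Gamma$ separately, and output the $p$ best sets.

Figure 2: Finding many approximate strong components

# 3 Analysis

## 3.1 Outline

Let $\ell_e=\|u_i-u_j\|$ be the length of the arc $e=ij$. The embedding guarantees that $\sum_eA_e\ell_e^2$ is small for every $A\in\mathcal A$. A Gaussian projection multiplies $\ell_e$ by a standard normal variable $z_e$.

It is natural to try to bound $\max_A\sum_eA_e\ell_e^2z_e^2$, the numerator of the reweighted Rayleigh quotient of the projection. However, $A$ is chosen after the $z_e$ and can favor the arcs on which they are large. This is where [LTW23] loses a logarithm.

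Following [LRTV12], we go straight to the $\ell_1$ quantity that the sweep needs. There the random factors can be separated from the circulation.

**Lemma 3.1.** *If $0\leqslant c_e\leqslant\ell_e\xi_e$ for all arcs $e$, then*
$$N(c)\leqslant\Big(\max_{A\in\mathcal A}\sum_eA_e\ell_e^2\Big)^{1/2}\Big(\sum_ew_e\xi_e^2\Big)^{1/2}.$$

*Proof.* Apply Cauchy–Schwarz to $\sum_eA_e\ell_e\xi_e$, and use $A\leqslant w$ in the second factor only. □

The first factor does not depend on the rounding. The second contains no maximum, so its expectation can be bounded one arc at a time.

Each rounded vector $x$ in Figures 1 and 2 has $x_i=x_j$ whenever $u_i=u_j$. Hence Lemma 3.1 applies to $c=\nabla x$, with the second sum equal to
$$\Xi(x)\stackrel{\text{def}}{=}\sum_{e:\,\ell_e>0}w_e\frac{(\nabla x)_e^2}{\ell_e^2}.$$
Theorem 1.2 then follows from the next two lemmas.

**Lemma 3.2.** *If $\mathrm{dev}(x)>0$, then step 3 of Figure 1 returns a set $S$ with $\phi(S)\leqslant N(\nabla x)/\mathrm{dev}(x)$.*

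**Lemma 3.3.** *In Figure 1, $\ \mathbb E[\mathrm{dev}(x)]\geqslant1$, $\ \mathbb E[\mathrm{dev}(x)^2]\leqslant12$ and $\ \mathbb E[\Xi(x)]\leqslant24$.*

For many cuts we need a sweep that stays inside the support of its input.

**Lemma 3.4.** *Let $y_1,\dots,y_h\in\mathbb R^V_{\geqslant0}$ be nonzero and have disjoint supports, and let $c=\sum_a\nabla y_a$. In polynomial time one can find an ordered partition $(L,U,R)$ with $\emptyset\ne U\subseteq\bigcup_a\mathrm{supp}(y_a)$ and the following property. Let $F$ consist of the backward arcs and the arcs inside $U$ that join different supports. Then*
$$\frac{w(F)}{\mathrm{vol}(U)}\leqslant\frac32\cdot\frac{N(c)}{\sum_a\|y_a\|_1}.$$

The vectors $x_a$ of Figure 2 have disjoint supports, since only the highest-scoring index has $h_a(y)>0$. We will bound the first two moments of their masses, and their total energy.

**Lemma 3.5.** *In Figure 2, $\ \mathbb E\big[\sum_aM_a\big]\geqslant k(1-B\eta)$ and $\ \mathbb E\big[\sum_aM_a^2\big]\leqslant k+k^2/m$.*

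**Lemma 3.6.** *In Figure 2, $\ \mathbb E\big[\sum_\Gamma\Xi(x_\Gamma)\big]\leqslant20kB/\eta$.*

## 3.2 Preliminaries

### The embeddings

**Lemma 3.7.**

*(a) For $1\leqslant k\leqslant n$ there are $u_i\in\mathbb R^n$ with*
$$\max_{A\in\mathcal A}\sum_eA_e\ell_e^2\leqslant2k\lambda_k^*,\qquad\sum_id_i\|u_i\|^2=k,\qquad\sum_{i,j}d_id_j\langle u_i,u_j\rangle^2\leqslant k.$$

*(b) There are $u_i\in\mathbb R^n$ with*
$$\max_{A\in\mathcal A}\sum_eA_e\ell_e^2\leqslant2\lambda_2^*,\qquad\sum_id_i\|u_i\|^2=1,\qquad\sum_id_iu_i=0.$$

*Proof.* For (a), let $\mathcal Y=\{Y:0\preceq Y\preceq I,\ \mathrm{tr}\,Y=k\}$. By Ky Fan's principle,
$$\min_{Y\in\mathcal Y}\mathrm{tr}(\mathcal L_AY)=\lambda_1(A)+\dots+\lambda_k(A)\leqslant k\lambda_k^*.$$
The trace is bilinear in $(A,Y)$, and both $\mathcal A$ and $\mathcal Y$ are compact and convex. By the minimax theorem, a single $Y\in\mathcal Y$ has $\mathrm{tr}(\mathcal L_AY)\leqslant k\lambda_k^*$ for all $A\in\mathcal A$.

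Let $u_i$ be the $i^{th}$ column of $Y^{1/2}$ divided by $\sqrt{d_i}$. The three sums in (a) are then $2\,\mathrm{tr}(\mathcal L_AY)$, $\mathrm{tr}\,Y$ and $\mathrm{tr}\,Y^2$, and $\mathrm{tr}\,Y^2\leqslant\mathrm{tr}\,Y$.

For (b), argue in the same way with $\mathcal Y=\{Y\succeq0:\mathrm{tr}\,Y=1,\ YD^{1/2}\mathbf 1=0\}$. The minimum over this set is $\lambda_2(A)$. □

The maximum over $A$ is a linear program. After dualizing it, finding $Y$ is a semidefinite program.

### The sweeps

The following is linear programming duality for the definition of $N(c)$.

**Fact 3.8.** *For every $c:E\to\mathbb R_{\geqslant0}$ there are $r:V\to\mathbb R$ and $q:E\to\mathbb R_{\geqslant0}$ with*
$$c_{ij}+r_i-r_j\leqslant q_{ij}\quad\text{for all }ij\in E,\qquad\sum_ew_eq_e=N(c).$$

*Proof of Lemma 3.2.* Take $r,q$ for $c=\nabla x$. Since $2x=(r+x)-(r-x)$, some $y\in\{r+x,r-x\}$ has $\mathrm{dev}(y)\geqslant\mathrm{dev}(x)$. Both choices satisfy $y_i-y_j\leqslant q_{ij}$ on every arc.

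The arc $ij$ leaves $S_t=\{y>t\}$ exactly when $y_j\leqslant t<y_i$. Therefore
$$\int w(\delta^+(S_t))\,dt\leqslant N(\nabla x).$$
Splitting the integral at a median of $y$ gives
$$\int\min\{\mathrm{vol}(S_t),\mathrm{vol}(\bar S_t)\}\,dt=\mathrm{dev}(y).$$
Some $t$ does at least as well as the ratio of the two integrals. □

*Proof of Lemma 3.4.* Take $r,q$ for $c$, and put $y=\sum_ay_a$, so that $\nabla y\leqslant c$. For $t\in\mathbb R$ let
$$L_t=\{r+y\leqslant t\},\qquad U_t=\{r-y\leqslant t<r+y\},\qquad R_t=\{r-y>t\}.$$
Then $U_t\subseteq\mathrm{supp}(y)$ and $\int\mathrm{vol}(U_t)\,dt=2\|y\|_1$. An arc $ij$ can belong to the corresponding set $F_t$ in three ways.

- It leaves $R_t$. Then $r_j-y_j\leqslant t<r_i-y_i$.
- It enters $L_t$. Then $r_j+y_j\leqslant t<r_i+y_i$.
- It lies inside $U_t$ and joins different supports. Then $r_j-y_j\leqslant t<r_i+y_i$, and $c_{ij}=y_i+y_j$.

Each case confines $t$ to an interval of length at most $c_{ij}+r_i-r_j\leqslant q_{ij}$. Thus $\int w(F_t)\,dt\leqslant3N(c)$, and some $t$ with $U_t\neq\emptyset$ has the required ratio. There are only $\mathcal O(n)$ partitions to try. □

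### Gaussian estimates

If $z$ is standard normal and $y$ is a centered Gaussian on the same probability space, then Cauchy–Schwarz gives
$$\mathbb E[z^2y^2]\leqslant3\,\mathbb E[y^2].\tag{1}$$
For a unit vector $y$, let $\mathrm{gap}(y)$ be the difference between the largest and second largest of the scores $|\langle g_a,y\rangle|$, $a\in[m]$.

**Lemma 3.9.** $\mathbb P[\mathrm{gap}(y)<\eta]\leqslant B\eta$.

*Proof.* Condition on the index of the largest score and on all the other scores, and let $v$ be the largest of those. The top score is then distributed as $|z|$ conditioned on $|z|>v$, with $z$ standard normal.

By the standard Mills ratio bound, the hazard rate of $|z|$ at $t\geqslant0$ is at most $t+1$. Since $\eta\leqslant1$, the conditional probability is at most $\eta(v+2)$. Finally, $\mathbb E[v]\leqslant\mathbb E\max_a|\langle g_a,y\rangle|\leqslant\sqrt{2\ln(2m)}$. □

**Lemma 3.10.** *For unit vectors $y,y'$,*
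$$\mathbb E\Big[\Big(\sum_a|h_a(y)-h_a(y')|\Big)^2\Big]\leqslant\frac{\pi^2B}{\eta}\|y-y'\|^2.$$

*Proof.* Join $y$ to $y'$ by a unit-speed great-circle arc $\gamma$ of length $\alpha\leqslant\frac\pi2\|y-y'\|$. Each function $h_a(\gamma(\tau))$ is Lipschitz in $\tau$.

Fix $\tau$. Almost surely the scores at $\gamma(\tau)$ are distinct and nonzero, and their gap is not $\eta$. If $a_1,a_2$ are the two highest-scoring indices, then
$$\sum_a\Big|\frac{d}{d\tau}h_a(\gamma(\tau))\Big|\leqslant\frac{\mathbb I[\mathrm{gap}(\gamma(\tau))<\eta]}{\eta}\Big(|\langle g_{a_1},\dot\gamma(\tau)\rangle|+|\langle g_{a_2},\dot\gamma(\tau)\rangle|\Big).$$
The unit vector $\dot\gamma(\tau)$ is orthogonal to $\gamma(\tau)$. So the variables $\langle g_a,\dot\gamma(\tau)\rangle$ are standard normal and independent of the scores. By Lemma 3.9, the right side has second moment at most $4B/\eta$.

Integrating over $\tau$ with Cauchy–Schwarz and Fubini bounds the expectation in the lemma by $4\alpha^2B/\eta$. □

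The last estimate is a version of the Hermite calculation in [LRTV12].

**Lemma 3.11.** *For unit vectors $y,y'$,* $\ \mathbb E\big[\sum_ah_a(y)h_a(y')\big]\leqslant\frac1m+\langle y,y'\rangle^2$.

*Proof.* For $z\in\mathbb R^m$, let $I_a(z)$ indicate that $|z_a|>|z_b|$ for all $b\neq a$. Put $z_a=\langle g_a,y\rangle$, $z'_a=\langle g_a,y'\rangle$ and $\rho=\langle y,y'\rangle$. Then $h_a(y)\leqslant I_a(z)$ and $h_a(y')\leqslant I_a(z')$. Expanding in orthonormal Hermite polynomials,
$$\mathbb E[I_a(z)I_a(z')]=\sum_\alpha\widehat{I_a}(\alpha)^2\rho^{|\alpha|}.$$
The function $I_a$ is even, so only even degrees occur. Its constant coefficient is $1/m$, and $\sum_\alpha\widehat{I_a}(\alpha)^2=1/m$. The sum is therefore at most $1/m^2+\rho^2/m$. Now add over $a$. □

## 3.3 Main Proof

**The denominator and the numerator**

*Proof of Lemma 3.3.* Let $Q=\sum_id_if_i^2$. Then $\mathbb E[Q]=1$, and $\mathbb E[Q^2]\leqslant3$ by (1). The $d$-weighted mean of $f$ is zero, and a median lies within one standard deviation of the mean. Hence
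$$\nu^2\leqslant Q/\mathrm{vol}(V).\tag{2}$$
Zero is a median of $x$, so
$$\mathrm{dev}(x)=\sum_id_i(f_i-\nu)^2=Q+\nu^2\,\mathrm{vol}(V)\in[Q,2Q].$$
This proves the first two bounds.

For an arc $e=ij$ with $\ell_e>0$, the variable $z_e=(f_i-f_j)/\ell_e$ is standard normal. Put $z_e=0$ if $\ell_e=0$. The inequality $\big|a|a|-b|b|\big|\leqslant|a-b|(|a|+|b|)$ gives
$$(\nabla x)_e\leqslant\ell_e\xi_e,\qquad\xi_e\stackrel{\text{def}}{=}|z_e|\big(|f_i-\nu|+|f_j-\nu|\big).\tag{3}$$
By (1) and (2), for every vertex $i$,
$$\mathbb E\big[z_e^2(f_i-\nu)^2\big]\leqslant2\,\mathbb E[z_e^2f_i^2]+\frac{2\,\mathbb E[z_e^2Q]}{\mathrm{vol}(V)}\leqslant6\|u_i\|^2+\frac6{\mathrm{vol}(V)}.$$
The arcs at $i$ have total weight $d_i$. Therefore
$$\mathbb E[\Xi(x)]\leqslant\sum_ew_e\,\mathbb E[\xi_e^2]\leqslant2\sum_id_i\Big(6\|u_i\|^2+\frac6{\mathrm{vol}(V)}\Big)=24.\qquad\square$$

**Putting it together**

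*Proof of the upper bound in Theorem 1.2.* Lemmas 3.1, 3.3 and 3.7(b) give
$$\mathbb E[N(\nabla x)]\leqslant\sqrt{2\lambda_2^*}\;\mathbb E\sqrt{\Xi(x)}\leqslant\sqrt{48\lambda_2^*}.$$
By Lemma 3.2, $\phi(G)\,\mathrm{dev}(x)\leqslant N(\nabla x)$ for every outcome. Taking expectations yields $\phi(G)\leqslant\sqrt{48\lambda_2^*}\leqslant7\sqrt{\lambda_2^*}$.

It remains to bound the success probability of the algorithm. If $\lambda_2^*=0$, it succeeds almost surely. Otherwise let $X=7\,\mathrm{dev}(x)-N(\nabla x)/\sqrt{\lambda_2^*}$. Then $\mathbb E[X]\geqslant7-\sqrt{48}$ and $\mathbb E[X_+^2]\leqslant49\cdot12$. By Cauchy–Schwarz, $X>0$ with probability at least an absolute constant. In that event $\mathrm{dev}(x)>0$, and Lemma 3.2 supplies the set. □

**Vertex expansion**

*Proof of the upper bound in Theorem 1.3.* Replace $d$ by $\pi$ throughout, and let $\mathcal A$ be the set of circulations with inflow at most $\pi_j$ at each $j$. Lemma 3.7(b) holds with the same proof, now with $\lambda_2^v$. We round as in Figure 1, so (2), (3) and $\mathbb E[\mathrm{dev}(x)]\geqslant1$ still hold.

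Duality now gives $r$ and $q:V\to\mathbb R_{\geqslant0}$ with $(\nabla x)_{ij}+r_i-r_j\leqslant q_j$ on every arc, and $\sum_j\pi_jq_j=N(\nabla x)$. For $y=r\pm x$, a vertex $j$ can lie in $\partial^+\{y>t\}$ only if $y_j\leqslant t<y_j+q_j$. The proof of Lemma 3.2 thus gives
$$\psi(G)\,\mathrm{dev}(x)\leqslant N(\nabla x).$$

Let $Z_i$ be the maximum of $|z_e|$ over the arcs at $i$. These arcs carry total flow at most $2\pi_i$. So for every $A\in\mathcal A$,
$$\sum_eA_e\xi_e^2\leqslant W\stackrel{\text{def}}{=}4\sum_i\pi_iZ_i^2(f_i-\nu)^2.$$
Cauchy–Schwarz and (3) give $N(\nabla x)\leqslant\sqrt{2\lambda_2^vW}$.

The tail bound $\mathbb P[Z_i>t]\leqslant2\Delta e^{-t^2/2}$ implies $\mathbb E[Z_i^4]=\mathcal O(\log^2(2\Delta))$. Consequently $\mathbb E[Z_i^2y^2]\leqslant\kappa\,\mathbb E[y^2]$ for every centered Gaussian $y$, with $\kappa=\mathcal O(\log(2\Delta))$. Using this in place of (1), the calculation in Lemma 3.3 gives $\mathbb E[W]\leqslant16\kappa$. Hence $\psi(G)\leqslant\sqrt{32\kappa\lambda_2^v}$. □

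## 3.4 Many Cuts

**Moments of the masses**

*Proof of Lemma 3.5.* We have $\sum_ah_a(y)=1$ whenever $\mathrm{gap}(y)\geqslant\eta$. The first bound therefore follows from Lemma 3.9 and $\sum_id_i\|u_i\|^2=k$. For the second, sum over vertices with nonzero vectors and apply Lemmas 3.11 and 3.7(a):
$$\mathbb E\Big[\sum_aM_a^2\Big]\leqslant\sum_{i,j}d_id_j\|u_i\|^2\|u_j\|^2\Big(\frac1m+\langle\tilde u_i,\tilde u_j\rangle^2\Big)\leqslant\frac{k^2}m+k.\qquad\square$$

**Expected energy**

*Proof of Lemma 3.6.* Take an arc $e$ with $\ell_e>0$, and name its endpoints $i,j$ so that $\|u_i\|\geqslant\|u_j\|$. Since $\sum_ah_a\leqslant1$,
$$\sum_a(\nabla x_a)_e\leqslant\big(\|u_i\|^2-\|u_j\|^2\big)+\|u_j\|^2\sum_a|h_a(\tilde u_i)-h_a(\tilde u_j)|.$$
The last term is absent if $u_j=0$. The first term is at most $2\|u_i\|\ell_e$. If $u_j\neq0$, the identity
$$\ell_e^2=(\|u_i\|-\|u_j\|)^2+\|u_i\|\|u_j\|\,\|\tilde u_i-\tilde u_j\|^2$$
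shows that $\|u_j\|\,\|\tilde u_i-\tilde u_j\|\leqslant\ell_e$. By Lemma 3.10,
$$\frac1{\ell_e^2}\,\mathbb E\Big[\Big(\sum_a(\nabla x_a)_e\Big)^2\Big]\leqslant8\|u_i\|^2+\frac{2\pi^2B}\eta\|u_j\|^2\leqslant\frac{20B}\eta\big(\|u_i\|^2+\|u_j\|^2\big).$$
For any grouping, $\sum_\Gamma(\nabla x_\Gamma)_e^2\leqslant\big(\sum_a(\nabla x_a)_e\big)^2$. Multiplying by $w_e$ and summing over the arcs gives the bound $(20B/\eta)\sum_id_i\|u_i\|^2=20kB/\eta$. □

**Counting the groups** Let $T=640(kB/s)^2$, and call a group $\Gamma$ *good* if $\Xi(x_\Gamma)\leqslant T$.

**Proposition 3.12.** *With probability at least $1/(64k)$, there are at least $p$ good groups.*

*Proof.* Let $K$ be the number of groups. An index with $M_a\geqslant1/16$ contributes $1\geqslant2M_a-M_a^2$ to $K$.

Suppose the other indices form $K'$ groups. Their total mass is less than $K'/8+1/16$, so their sum of $2M_a-M_a^2$ is at most $K'+1/8$. Therefore
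$$K\geqslant\sum_a(2M_a-M_a^2)-\frac18.$$
By Lemma 3.5 and the choice of parameters,
$$\mathbb E[K]\geqslant k-2kB\eta-\frac{k^2}m-\frac18=k-\frac s4-\frac14\geqslant k-\frac s2.$$
By Lemma 3.6, the expected number of groups that are not good is at most $20kB/(\eta T)=s/4$. So the number $J$ of good groups satisfies
$$\mathbb E[J]\geqslant k-\frac{3s}4=p-1+\frac s4.$$
The total mass is at most $k$, so $J\leqslant16k$ always. It follows that $\mathbb P[J\geqslant p]\geqslant s/(64k)$. □

**Putting it together**

*Proof of the upper bound in Theorem 1.4.* A good group has $\|x_\Gamma\|_1\geqslant1/16$. By Lemmas 3.1 and 3.7(a), it also has $N(\nabla x_\Gamma)\leqslant\sqrt{2k\lambda_k^*T}$. Lemma 3.4 with $h=1$ gives a nonempty $S_\Gamma\subseteq\mathrm{supp}(x_\Gamma)$ with
$$\theta(S_\Gamma)\leqslant24\sqrt{2k\lambda_k^*T}=\mathcal O\Big(\frac ks\sqrt{k\lambda_k^*\log(2k)}\Big).$$
These sets are disjoint. By Proposition 3.12, an expected $\mathcal O(k)$ repetitions produce $p$ of them. □

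*Proof of Theorem 1.6.* Take $p=\lceil k/2\rceil$, so that $s\geqslant k/2$ and $T=\mathcal O(\log(2k))$. Fix an outcome with $p$ good groups. Keep the $h=\lceil p/2\rceil\geqslant k/4$ of them whose supports have least volume, and call their vectors $y_1,\dots,y_h$. Each of these supports has volume at most $\mathrm{vol}(V)/(p-h+1)\leqslant4\,\mathrm{vol}(V)/k$.

Let $c=\sum_a\nabla y_a$. An arc meets at most two supports, so $c_e^2\leqslant2\sum_a(\nabla y_a)_e^2$. Lemma 3.1 gives $N(c)\leqslant\sqrt{2k\lambda_k^*}\sqrt{2hT}$, while $\sum_a\|y_a\|_1\geqslant h/16$. Lemma 3.4 now yields $U$ and $F$ with
$$\frac{w(F)}{\mathrm{vol}(U)}\leqslant48\sqrt{\frac{k\lambda_k^*T}h}\leqslant96\sqrt{\lambda_k^*T}.$$
The graph $G-F$ has no backward arcs, so $U$ is a union of its strong components. It has no arcs inside $U$ between different supports, so each of these components lies in a single support. □

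# 4 Lower Bounds

**Lemma 4.1.** *For every $A\in\mathcal A$ and nonempty $S$, we have $A(\delta^+(S))\leqslant\theta(S)\,\mathrm{vol}(S)$.*

*Proof.* Fix an ordered partition $(L,S,R)$. The flow from $S$ to $R$ is at most the total flow into $R$, which equals the total flow out of $R$. Every arc out of $R$ is backward, and so is every arc from $S$ to $L$. These two sets of arcs are disjoint, and $A\leqslant w$. □

*Proof of the lower bounds in Theorems 1.2, 1.3 and 1.4.* Let $A\in\mathcal A$. A circulation has equal flow into and out of $S$, so $\mathbf 1_S^TL_A\mathbf 1_S=A(\delta^+(S))$. Testing the centered indicator of $S$ gives
$$\lambda_2(A)\leqslant\frac{A(\delta^+(S))\,\mathrm{vol}(V)}{\mathrm{vol}(S)\,\mathrm{vol}(\bar S)}\leqslant2\phi(S).$$
In the vertex setting, the same test applies with $A(\delta^+(S))\leqslant\pi(\partial^+S)$.

Now let $S_1,\dots,S_k$ be disjoint and nonempty, and let $f=\sum_at_a\mathbf 1_{S_a}$. Use $(f_i-f_j)^2\leqslant2f_i^2+2f_j^2$ on the arcs that enter or leave some $S_a$. On all other arcs $f_i=f_j$. By Lemma 4.1,
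$$f^TL_Af\leqslant2\sum_at_a^2A(\delta^+(S_a))\leqslant2\max_a\theta(S_a)\sum_id_if_i^2.$$
These functions form a $k$-dimensional space, so $\lambda_k(A)\leqslant2\max_a\theta(S_a)$. □

# 5 Bipartite Components

*Proof of Theorem 1.7.* For the lower bound, take a partition attaining $\beta(G)$ and let $f=\mathbf 1_{S^+}-\mathbf 1_{S^-}$. For $A\in\mathcal A$,
$$\frac12\sum_{ij\in E}A_{ij}(f_i+f_j)^2=2A(\text{arcs inside }S^+\text{ or inside }S^-)+A(\delta^+(S)).$$
By the proof of Lemma 4.1, this is at most $2\beta(G)\,\mathrm{vol}(S)$. Since $\sum_id_if_i^2=\mathrm{vol}(S)$, we get $\zeta^*\leqslant2\beta(G)$.

For the upper bound, repeat the proof of Lemma 3.7 with the signless form and $\mathcal Y=\{Y\succeq0:\mathrm{tr}\,Y=1\}$. This gives vectors with $\sum_id_i\|u_i\|^2=1$ and $\max_A\sum_eA_e\ell_e^2\leqslant2\zeta^*$, where now $\ell_{ij}=\|u_i+u_j\|$.

Put $f_i=\langle g,u_i\rangle$, $x_i=f_i|f_i|$ and $c_{ij}=|x_i+x_j|$. Let $z_e=(f_i+f_j)/\ell_e$, or $0$ if $\ell_e=0$. Then $c_e\leqslant\ell_e\xi_e$ with $\xi_e=|z_e|(|f_i|+|f_j|)$. By (1), $\mathbb E\sum_ew_e\xi_e^2\leqslant6$. Lemma 3.1 gives
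$$\mathbb E[N(c)]\leqslant\sqrt{12\zeta^*},\qquad\text{while}\qquad\mathbb E\|x\|_1=1.$$

Take $r,q$ from Fact 3.8. Let
$$L_t=\{r+|x|\leqslant t\},\qquad S_t=\{r-|x|\leqslant t<r+|x|\},\qquad R_t=\{r-|x|>t\},$$
and split $S_t$ according to the sign of $x$. Then $\int\mathrm{vol}(S_t)\,dt=2\|x\|_1$.

If the arc $ij$ is bad at level $t$, then some $\sigma\in\{\pm1\}$ satisfies
$$r_j-\sigma x_j\leqslant t<r_i+\sigma x_i.$$
Indeed, if the arc leaves $R_t$, choose $\sigma$ with $\sigma x_j=|x_j|$. If it goes from $S_t$ to $L_t$, or lies inside one side of $S_t$, choose $\sigma$ with $\sigma x_i=|x_i|$.

For each $\sigma$, this interval has length at most $q_{ij}$. The weight of the bad arcs therefore integrates to at most $2N(c)$, and so $\beta(G)\|x\|_1\leqslant N(c)$. Taking expectations gives $\beta(G)\leqslant\sqrt{12\zeta^*}\leqslant4\sqrt{\zeta^*}$. □

# 6 The Factor $\sqrt k$

*Proof of Proposition 1.5.* Take vertices $o,o',v_1,\dots,v_{2k}$. The arcs are $o\to v_a$ and $v_a\to o'$ for each $a$, together with $o'\to o$. All have weight $1$.

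A circulation $A\in\mathcal A$ sends some amount $t_a$ through $v_a$, with $\sum_at_a\leqslant1$. At least $k$ of the $t_a$ are at most $1/k$. A function $f$ supported on the corresponding vertices has
$$f^TL_Af=\sum_at_af_{v_a}^2\leqslant\frac1{2k}\sum_id_if_i^2.$$
Hence $\lambda_k^*\leqslant1/(2k)$.

Among any $p$ disjoint nonempty sets, at least $p-2$ avoid both $o$ and $o'$. One of these, say $S$, has volume at most $4k/(p-2)$. The unit circulation along a triangle through a vertex of $S$ has $A(\delta^+(S))=1$. By Lemma 4.1,
$$\theta(S)\geqslant\frac{p-2}{4k}\geqslant\frac1{16}.\qquad\square$$

# References

[ACMM05] A. Agarwal, M. Charikar, K. Makarychev and Y. Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF Deletion, and directed cut problems. STOC 2005.

[Alo86] N. Alon. Eigenvalues and expanders. *Combinatorica*, 1986.

[AM85] N. Alon and V. Milman. $\lambda_1$, isoperimetric inequalities for graphs, and superconcentrators. *J. Combin. Theory Ser. B*, 1985.

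[BDX04] S. Boyd, P. Diaconis and L. Xiao. Fastest mixing Markov chain on a graph. *SIAM Review*, 2004.

[Chu05] F. Chung. Laplacians and the Cheeger inequality for directed graphs. *Annals of Combinatorics*, 2005.

[CMM06] M. Charikar, K. Makarychev and Y. Makarychev. Near-optimal algorithms for unique games. STOC 2006.

[Fil91] J. A. Fill. Eigenvalue bounds on convergence to stationarity for nonreversible Markov chains, with an application to the exclusion process. *Ann. Appl. Probab.*, 1991.

[KLT22] T. C. Kwok, L. C. Lau and K. C. Tung. Cheeger inequalities for vertex expansion and reweighted eigenvalues. FOCS 2022.

[Li26] Y. Li. A sharp higher-order Cheeger inequality. arXiv:2609.35369, 2026.

[LOT14] J. R. Lee, S. Oveis Gharan and L. Trevisan. Multiway spectral partitioning and higher-order Cheeger inequalities. *J. ACM*, 2014.

[LRTV12] A. Louis, P. Raghavendra, P. Tetali and S. Vempala. Many sparse cuts via higher eigenvalues. STOC 2012.

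[LRV13] A. Louis, P. Raghavendra and S. Vempala. The complexity of approximating vertex expansion. FOCS 2013.

[LTW23] L. C. Lau, K. C. Tung and R. Wang. Cheeger inequalities for directed graphs and hypergraphs using reweighted eigenvalues. STOC 2023.

[LTW24] L. C. Lau, K. C. Tung and R. Wang. Fast algorithms for directed graph partitioning using flows and reweighted eigenvalues. SODA 2024.

[OZ22] S. Olesker-Taylor and L. Zanetti. Geometric bounds on the fastest mixing Markov chain. ITCS 2022.

[Pis86] G. Pisier. Probabilistic methods in the geometry of Banach spaces. Lecture Notes in Mathematics 1206, 1986.

[RST12] P. Raghavendra, D. Steurer and M. Tulsiani. Reductions between expansion problems. CCC 2012.

[Tre09] L. Trevisan. Max Cut and the smallest eigenvalue. STOC 2009.

[Yos16] Y. Yoshida. Nonlinear Laplacian for digraphs and its applications to network analysis. WSDM 2016.
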